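# Girth of Real-Weighted Planar Digraphs in $O(n\sqrt{\log n\log\log n})$ Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We present a Las Vegas algorithm for the girth of an $n$-vertex planar digraph with real, possibly negative, edge weights. Its expected running time is $O(n\sqrt{\log n\log\log n})$, whereas the best bound that follows from earlier work is $O(n\log n)$. In the same time it finds a shortest cycle or a negative cycle, and it also solves the single-source shortest path problem. For integer weights that are at least $-C$, we compute the girth in $O(n\log\log(nC))$ expected time.

## 1 Introduction

In a weighted digraph, the *girth* is the least weight of a directed cycle. It is taken to be $\infty$ when there is no cycle and $-\infty$ when some cycle is negative, so computing it includes detecting negative cycles.

For planar digraphs with non-negative weights, Weimann and Yuster [25] obtained $O(n^{3/2})$ time. Wulff-Nilsen [26] achieved $O(n\log^3 n)$ time and linear space for all real weights. The non-negative case was later solved in $O(n\log n\log\log n)$ time by Liang and Lu [22] and in $O(n\log\log n)$ time by Mozes, Nikolaev, Nussbaum and Weimann [23].

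Real weights reduce to non-negative ones once a feasible price function is known, and finding one is now the bottleneck. The time for this went from $O(n\log^3n)$ [6] to $O(n\log^2n)$ [18], then to $O(n\log^2n/\log\log n)$ [24], and very recently to $O(n\log n)$ [27, Theorem S1.1]. The last result assumes that there is no negative cycle, but one can impose a time limit and check the output. Together with [23], it thus gives the girth in $O(n\log n)$ time. For integer weights that are at least $-C$, Karczmarz [13] finds a feasible price function in $O(n\log(nC))$ time.

We go below $n\log n$. For real weights, we find a feasible price function or a negative cycle, and hence the girth, in $O(n\sqrt{\log n\log\log n})$ expected time. For integer weights we compute the girth in $O(n\log\log(nC))$ expected time, which matches [23] whenever $\log C$ is polylogarithmic in $n$. We do not reach that bound for all real weights. Our algorithms are randomized, unlike that of [26], but their output is always correct.

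As in [11, 23], we compute the dense distance graphs of an $r$-division once, in $O(n\log r)$ time. Afterwards a run of Dijkstra's algorithm takes only about $n/\sqrt r$ time. Our main task is to remove the negative weights with $2^{O(\sqrt{\log n\log\log n})}$ such runs.

For this we draw on recent work on general graphs. Betweenness reduction is due to Fineman [7]. Its recursive use together with shortcut edges was developed in [19, 20, 15]. Hair, Li, Li and Zhang [9] reached $m^{1+o(1)}$ time for graphs with $m$ edges, by showing that local searches are small after betweenness reduction and by "unfolding" old shortcuts. Our Lemmas 2 and 3 play the roles of these two ideas. We cannot use those algorithms as they stand: they add shortcuts edge by edge, and the dense distance graphs have $\Theta(n)$ edges in total. Our version only makes whole copies of the graph and runs Dijkstra's algorithm on them.

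Section 2 fixes notation and lists the results we use. Section 3 shows how to update a price function when edges are added, and Section 4 applies this to the girth. Section 5 deals with reporting a cycle and Section 6 with integer weights. Section 7 closes with open problems.

## 2 Definitions and Notation

Arithmetic operations and comparisons on weights take constant time. Logarithms are binary, and $\Lambda(x)=\sqrt{\log x\log\log x}$ for $x\ge4$. We write $d_H(u,v)$ for the distance from $u$ to $v$ in a digraph $H$. An edge of weight $\infty$ is regarded as absent.

A *price function* $p$ assigns a real number to each vertex. The *reduced weight* of an edge $(u,v)$ is $p(u)+w(u,v)-p(v)$, and $p$ is *feasible* if no reduced weight is negative. Passing to reduced weights preserves the weight of every cycle.

A *search* in $H$ takes labels $a(u)\in\mathbb R\cup\{\infty\}$ and computes
$$a^*(v)=\min_u\{a(u)+d_H(u,v)\}$$
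for all $v$, together with a forest of paths attaining these values. If $p$ is feasible, then so is $\min\{a^*,p+c\}$ for each constant $c$. For large $c$, this function equals $a^*$ where $a^*$ is finite and is as large as we wish elsewhere. We call it a *completion* of $a$.

A matrix $M$ is *Monge* if $M_{ij}+M_{i'j'}\le M_{ij'}+M_{i'j}$ whenever $i<i'$ and $j<j'$. A *block* is the set of all edges from one ordered vertex set (its rows) to another (its columns), weighted by a Monge matrix whose entries can be read in constant time. A *Monge graph* $H$ is a digraph given by blocks and individually listed edges. Its *size* $|H|$ counts the vertices, the listed edges, and the rows and columns of all blocks. Monge graphs are closed under reversal, disjoint union, adding edges and taking induced subgraphs. Copies of a block share their matrix.

We use four known results.

**Fact 1** ([6, 12]; see also [8]). *Given a feasible price function, a search in a Monge graph $H$ takes $|H|\log^{O(1)}|H|$ time.*

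This is the Dijkstra implementation of Fakcharoenphol and Rao, with the range-minimum structure of [12] to handle prices. It is usually stated for dense distance graphs, but it keeps one data structure per block and uses no other property of the graph.

**Fact 2** ([6, 16, 24]; see [8, Lemma 11]). *Let $R$ be a plane digraph with $O(r)$ vertices and a given feasible price function, in which the reverse of each edge is present. Let $\partial R$ be a set of $O(\sqrt r)$ vertices lying on $O(1)$ faces. In $O(r\log r)$ time we can build a Monge graph on $\partial R$ with the same distances as $R$. It takes $O(r)$ space, and each vertex lies in $O(\log r)$ blocks.*

This graph is the *dense distance graph* of $R$.

**Fact 3** ([17]). *For a triangulated plane graph $G$ with $n$ vertices, and $r\le n$ larger than a constant, we can build in $O(n)$ time a binary tree of subgraphs, called regions, with root $G$ and height $O(\log n)$. An internal region with $n_R$ vertices is the union of its two children, and these share $O(\sqrt{n_R})$ vertices. There are $O(n/r)$ leaves, called pieces. A piece $R$ has $O(r)$ vertices. The set $\partial R$ of vertices that it shares with other pieces has size $O(\sqrt r)$ and lies on $O(1)$ faces of $R$.*

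This is the decomposition tree of [17], cut off at its $r$-division.

**Fact 4** ([23]). *A shortest cycle in a planar digraph with non-negative weights can be found in $O(n\log\log n)$ time.*

The paper [23] assumes unique shortest paths. This can be enforced as in [5] after a linear-time test for a cycle of zero-weight edges.

## 3 Adding Edges to a Graph with Prices

Let $H$ be a Monge graph with a feasible price function. Let $K$ be a set of at most $k$ of its vertices, called *terminals*, where $k\ge4$. Let $F$ be a set of new weighted edges between terminals. We want a feasible price function for $H+F$. Planarity plays no role in this section. We set
$$t=\lceil\log k\rceil+1,\qquad q=2^{\lceil\Lambda(k)\rceil},\qquad \beta=4qt,\qquad D=2\beta t .$$

### 3.1 Networks

A *network* of *width* $\ell$ has $\ell$ *layers*, each a copy of $K$. Their elements are called *nodes*. One layer is the *input* and another is the *output*. Any ordered pair of nodes may be joined by a *direct edge*.

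A network also has *modules*. A module is a private copy of $H$ that is attached to one layer. Weighted *entry edges* may lead from any node of the network to any terminal of the module. For some terminals $v$, an *exit edge* of weight zero leads from $v$ in the module to the copy of $v$ in the layer to which the module is attached. The network has *load* $m$ if at most $m$ modules are attached to each layer.

A *step* is a direct edge, or a path from a node to a node through a single module. We require two properties.

- **(N1)** A direct or entry edge from a copy of $u$ to a copy of $v$ weighs at least as much as some walk from $u$ to $v$ in $H+F$.
- **(N2)** The nodes carry prices under which every step has non-negative reduced weight.

A network is a Monge graph of size $O(\ell(m+1)(|H|+\ell k^2))$. To extend the node prices into a module, label each of its terminals with the least value of "price of the tail plus weight" over its entry edges, and take a completion. By (N2) the result is feasible. So Fact 1 lets us search a network, forwards or backwards.

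We call a computation *cheap* if it takes $(\ell mD)^{O(1)}(|H|+k^2)\log^{O(1)}|H|$ time, where $\ell$ and $m\ge1$ bound the widths and loads of the networks given to it.

Fix $S\subseteq K$. The *matrix* of a network is the $S\times S$ matrix $X$ in which $X(u,v)$ is the distance from input $u$ to output $v$. Matrix products and powers are $(\min,+)$ products, and inequalities between matrices are entrywise. We need two operations.

- To *concatenate* two networks, join output $v$ of the first to input $v$ of the second by a zero-weight edge, for each $v\in S$. The widths add and the matrices multiply.
- To *wrap* a network, add a new input layer and a new output layer. For $v\in S$, add zero-weight edges from the new input $v$ to the old input $v$, from the old output $v$ to the new output $v$, and from the new input $v$ to the new output $v$. This replaces $X(v,v)$ by $\min\{X(v,v),0\}$.

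Neither operation increases the load. The new edges run in one direction between the parts, so shifting the prices of each part by a constant gives (N2). In a wrapped network, no step leaves the output layer and $X^{i+1}\le X^i$ for all $i$.

Given $\pi:S\to\mathbb R$, a pair $(u,v)$ is a *violation* in $X$ if $\pi(u)+X(u,v)<\pi(v)$. We call $\pi$ *feasible* for $X$ if there is no violation. We call it *sparse* for $X$ if for each $v$ there are at most $D$ violations $(u,v)$. Both properties pass from $X$ to any $X'\ge X$.

We will construct a recursive procedure $\mathrm{Solve}(\mathcal N,S)$. It returns a feasible $\pi$ for the matrix of the network $\mathcal N$, or correctly reports that $H+F$ has a negative cycle. Such a report ends the whole computation.

We need a superimposed code [14], and a folklore construction suffices. Number the terminals with integers in $[1,k]$, and let $\mathcal F$ consist of their residue classes modulo each of the first $Dt$ primes. Then $|\mathcal F|=D^{O(1)}$. A product of at most $D$ non-zero differences of terminals has fewer than $Dt$ prime factors. Hence:

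$(*)$ For every $T\subseteq K$ with $|T|\le D$ and every $u\in K\setminus T$, some member of $\mathcal F$ contains $u$ and is disjoint from $T$.

**Lemma 1.** *Given a network and $\pi:S\to\mathbb R$, let the value of $u\in S$ at a node $z$ be $\pi(u)$ plus the distance from input $u$ to $z$. It is cheap to list, for every node, $D+1$ terminals of smallest value together with their values. If fewer have finite value, all of those are listed.*

*Proof.* For each $A\in\mathcal F$, search from the inputs in $A\cap S$ with labels $\pi$. At each node reached, record the source that attains the minimum.

Suppose that $u$ has finite value at $z$ and is never recorded there. Let $T$ be the set of terminals recorded at $z$ whose value is at most that of $u$. If $|T|\le D$, the search for the set given by $(*)$ records at $z$ a terminal outside $T$ with value at most that of $u$, a contradiction. So $|T|>D$, and it suffices to keep the $D+1$ best recorded terminals. □

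### 3.2 Making violations rare

**Lemma 2.** *Let $|S|>D$, and let $M$ be the matrix of a network of width $\ell$ and load $m$. There is a procedure that returns a function sparse for $M$, correctly reports a negative cycle, or announces failure. It fails with probability at most $1/4$. It is cheap apart from one call to* Solve *with width $2t(\ell+2)$, load $m$, and at most $|S|/q$ terminals.*

*Proof.* Wrap the network and concatenate $t$ copies, and let $W$ be the resulting matrix. Draw $\lfloor|S|/q\rfloor$ elements of $S$ uniformly and independently, and let $S'$ be the set of those drawn. Call Solve on the network for $W^2$ and the set $S'$. Unless it reports a negative cycle, we get $\sigma$ with $\sigma(x')\le\sigma(x)+W^2(x,x')$ for all $x,x'\in S'$.

With two searches, find a constant $c$ such that $c+W(u,x)\ge\sigma(x)$ for all $u\in S$ and $x\in S'$, and compute
$$\pi_0(v)=\min\Big\{c,\ \min_{x\in S'}\big(\sigma(x)+W(x,v)\big)\Big\}.$$
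Then $\pi_0(u)+W(u,x)\ge\sigma(x)$ for all $u\in S$ and $x\in S'$. Therefore
$$\pi_0(u)+W(u,x)+W(x,v)\ge\pi_0(v)\qquad(u,v\in S,\ x\in S').\tag{1}$$

Say that $x\in S$ is *between* $u$ and $v$ if the inequality in (1) fails for $x$. For each pair $(u,v)$, fix before the sampling a set of $\beta$ elements $x$ with smallest $W(u,x)+W(x,v)$. The sample misses this set with probability at most $e^{-\beta/(2q)}=e^{-2t}\le1/(4k^2)$. So with probability at least $3/4$ it meets all these sets. In that event, (1) shows that fewer than $\beta$ elements are between any $u$ and $v$.

Next we run $t$ rounds of a Bellman–Ford iteration that tolerates a growing number of violations. For $i=1,\dots,t$, let $\pi_i(v)$ be the minimum of $\pi_{i-1}(v)$ and the $(2\beta i+1)$-th smallest of the numbers $\pi_{i-1}(u)+M(u,v)$, $u\in S$. Lemma 1 computes this. By definition,
$$\big|\{u:\pi_{i-1}(u)+M(u,v)<\pi_i(v)\}\big|\le2\beta i.\tag{2}$$
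If $\pi_t=\pi_{t-1}$, then $\pi_t$ is sparse by (2) and we return it. Otherwise we announce failure. It remains to exclude failure in the event above.

Say that $v$ *drops* in round $i$ if $\pi_i(v)<\pi_{i-1}(v)$. In that case more than $2\beta i$ elements $u$ satisfy
$$\pi_{i-1}(u)+M(u,v)\le\pi_i(v).\tag{3}$$
If $i\ge2$ and such a $u$ did not drop in round $i-1$, then $\pi_{i-2}(u)+M(u,v)<\pi_{i-1}(v)$. By (2) there are at most $2\beta(i-1)$ of these. So at least $2\beta$ elements satisfy (3) and dropped in round $i-1$.

Suppose that $v$ drops in round $t$. Going backwards through the rounds, we obtain at least $(2\beta)^t$ sequences $u_0,\dots,u_t=v$ with $\pi_{i-1}(u_{i-1})+M(u_{i-1},u_i)\le\pi_i(u_i)$ for all $i$. Summing these inequalities gives
$$\pi_0(u_0)+\sum_{i=1}^tM(u_{i-1},u_i)\le\pi_t(v)<\pi_0(v).$$
Hence $u_1,\dots,u_{t-1}$ are all between $u_0$ and $v$. There are at most $k\beta^{t-1}<(2\beta)^t$ such sequences, a contradiction. □

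### 3.3 Compressing a power

Let $\mathcal N$ be a wrapped network of width $\ell$ and load $m$, with matrix $X$. Concatenation realizes $X^h$ with width $h\ell$. We now show that, given a suitable sparse function, width $\ell+2$ is enough for a matrix that is at most $X^h$.

We first define the *opening* $\mathcal N^\circ$ of $\mathcal N$. Take two copies of $\mathcal N$, and write $z'$ and $z''$ for the two copies of a node $z$. Add a zero-weight edge $(z',z'')$ for every $z$. Let $f_i(z,x)$ be the least weight of an entry edge from $z$ to terminal $x$ in any module attached to layer $i$ of $\mathcal N$. Attach one more module to layer $i$ of the second copy. It has an entry edge of weight $f_i(z,x)$ from each $z'$ to each $x$, and it has all possible exit edges.

The input of $\mathcal N^\circ$ is that of the first copy, and its output is that of the second. Every new step leads from the first copy to the second, so a shift of prices gives (N2), and (N1) is inherited. Thus $\mathcal N^\circ$ is a network of width $2\ell$ and load $m+1$. Its matrix satisfies $X^\circ\le X$.

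**Lemma 3.** *Let $\mathcal Y$ be a network with matrix $Y\le X^h$, and let $\pi$ be sparse for $YX^\circ$. It is cheap to build a network of width $\ell+2$ and load $m+|\mathcal F|$ whose matrix is at most $X^h$.*

*Proof.* Concatenate $\mathcal Y$ and $\mathcal N^\circ$. For $u\in S$ and a node $z$ of $\mathcal N$, let $\delta'(u,z)$ and $\delta''(u,z)$ be the distances in this network from input $u$ to $z'$ and to $z''$. Note that $\delta''\le\delta'$.

*New prices.* Let $p$ be the node prices of $\mathcal N$. With one search, choose $c$ so that $p(z)-c\le\pi(u)+\delta''(u,z)$ for all $u$ and $z$. With a backward search, compute
$$\psi(z)=\max\Big\{p(z)-c,\ \max_{v\in S}\big(\pi(v)-d_{\mathcal N}(z,\text{output }v)\big)\Big\}.$$
These prices satisfy (N2) in $\mathcal N$.

Say that $u$ *undercuts* $z$ if $\pi(u)+\delta''(u,z)<\psi(z)$. If $z$ is undercut at all, then $\psi(z)$ is attained by some $v\in S$. For this $v$, every $u$ that undercuts $z$ gives a violation $(u,v)$ in $YX^\circ$. So each node is undercut by at most $D$ terminals.

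Let $Z(u)$ be the set of nodes $z$ with $\pi(u)+\delta'(u,z)<\psi(z)$. All of them are undercut by $u$. Let $Q(u,v)=Y(u,v)$ if $(u,v)$ is a violation in $Y$. Otherwise let $Q(u,v)$ be $0$ for $u=v$ and $\infty$ for $u\ne v$. Since $YX^\circ\le Y$, the function $\pi$ is sparse for $Y$. Lemma 1 therefore gives us $Q$, all undercutting pairs with their values $\delta''$, and all sets $Z(u)$ with their values $\delta'$.

*Construction.* Take one copy of $\mathcal N$ with prices $\psi$. Add a new input layer, whose node $\hat u$ has price $\pi(u)$ for $u\in S$, and a new output layer with sufficiently low prices. Then add the following, where $u$ and $v$ range over $S$.

1. A zero-weight edge from output $v$ of $\mathcal N$ to $\hat v$.
2. An edge of weight $Q(u,v)$ from $\hat u$ to the new output $v$.
3. For each node $y$ of $\mathcal N$, an edge $(\hat u,y)$ of weight $\max\{a(u,y),\psi(y)-\pi(u)\}$. Here $a(u,y)$ is the least of the following numbers, or $\infty$ if there is none:
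   - $Q(u,v)$, if $y$ is input $v$ of $\mathcal N$;
   - $\delta'(u,z)+w(z,y)$, for each direct edge $(z,y)$ of $\mathcal N$ with $z\in Z(u)$;
   - $\delta''(u,y)$, if $u$ undercuts $y$.
4. For each layer $i$ of $\mathcal N$ and each $A\in\mathcal F$, a module attached to layer $i$. For $u\in A\cap S$, its entry edge from $\hat u$ to terminal $x$ has weight $\min_{z\in Z(u)}(\delta'(u,z)+f_i(z,x))$. Its exit edges lead to those nodes of layer $i$ that no member of $A\cap S$ undercuts.

This is cheap, and the width and load are as claimed. Property (N1) follows from (N1) for $\mathcal Y$ and $\mathcal N^\circ$. The edges of types 1–3 have non-negative reduced weight by construction. A step from $\hat u$ to $y$ through a module of type 4 weighs at least $\delta''(u,y)$, because of the extra modules in $\mathcal N^\circ$. Since $u$ does not undercut $y$, its reduced weight is non-negative too. So (N2) holds.

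*Distances.* Let $u=u_0,\dots,u_g=v$ be a sequence in $S$ with $g\le h$, and put $L_j=\sum_{i=1}^jX(u_{i-1},u_i)$. We show by induction on $g$ that the distance from $\hat u$ to the new output $v$ is at most $L_g$. Note that $Y(u,u_j)\le L_j$ for all $j$.

If $\pi(u)+L_j<\pi(u_j)$ for all $j$ with $1\le j\le g$, then $Q(u,v)\le L_g$ and an edge of type 2 suffices. This includes the case $g=0$. Otherwise take the least $j\ge1$ with $\pi(u)+L_j\ge\pi(u_j)$. Then $Q(u,u_{j-1})\le L_{j-1}$. By induction it is enough to get from $\hat u$ to $\hat u_j$ with weight at most $L_j$.

Let $z_0,\dots,z_e$ be the nodes on a shortest path in $\mathcal N$ from input $u_{j-1}$ to output $u_j$. Let $\lambda_b$ be $L_{j-1}$ plus the weight of this path up to $z_b$. Then $\delta'(u,z_b)\le\lambda_b$ and $\lambda_e=L_j$. No step of $\mathcal N$ leaves $z_e$, so
$$\psi(z_e)=\max\{p(z_e)-c,\ \pi(u_j)\}\le\pi(u)+\lambda_e .$$
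Take the least $b$ with $\psi(z_b)\le\pi(u)+\lambda_b$. We claim that some step from $\hat u$ to $z_b$ weighs at most $\lambda_b$. The edge of type 3 is such a step whenever $a(u,z_b)\le\lambda_b$.

If $b=0$, then $a(u,z_0)\le Q(u,u_{j-1})\le\lambda_0$. If $b>0$, then $z_{b-1}\in Z(u)$ by the choice of $b$. When the path uses a direct edge from $z_{b-1}$ to $z_b$, or when $u$ undercuts $z_b$, we again have $a(u,z_b)\le\lambda_b$.

In the remaining case, $u$ does not undercut $z_b$, and the path goes from $z_{b-1}$ to $z_b$ through a module attached to the layer $i$ of $z_b$. By $(*)$, some $A\in\mathcal F$ contains $u$ and none of the terminals that undercut $z_b$. The new module for $i$ and $A$ has an exit edge to $z_b$. Enter it from $\hat u$ at the terminal where the path enters its own module, and follow the same route in $H$. This costs at most $\lambda_b$, and the claim follows.

From $z_b$ we continue along the path to $z_e$, and then take the edge of type 1 to $\hat u_j$. □

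### 3.4 The recursion

**Lemma 4.** *Let $X$ be the matrix of a wrapped network, and let $\pi$ be sparse for $X^{D+1}$. It is cheap to find a feasible function for $X$ or to establish that $H+F$ has a negative cycle.*

*Proof.* With $D+1$ backward searches, compute $\rho_i(u)=\max_v(\pi(v)-X^i(u,v))$ for $i\le D+1$. If $\rho_{D+1}=\rho_D$, this function is feasible for $X$.

Otherwise $\rho_{D+1}(u)>\rho_D(u)$ for some $u$. Let $u=u_0,\dots,u_{D+1}=v$ attain $\rho_{D+1}(u)$, and define $L_j$ as before. For $0\le j\le D$ we have
$$\pi(v)-L_{D+1}>\rho_D(u)\ge\pi(u_j)-L_j,$$
so $(u_j,v)$ is a violation in $X^{D+1}$. By sparsity, two of $u_0,\dots,u_D$ coincide. Deleting the closed part between them leaves a sequence of at most $D$ moves, which must have larger weight because $\rho_D(u)<\rho_{D+1}(u)$. So the closed part has negative weight. By (N1), $H+F$ has a negative cycle. □

We can now describe $\mathrm{Solve}(\mathcal N,S)$. First wrap $\mathcal N$, and let $X$ be the new matrix. If $|S|\le D$, every function is sparse and we apply Lemma 4. Otherwise put $\mathcal N_0=\mathcal N$ and do the following for $j=0,\dots,\lceil\log D\rceil$.

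1. Let $\mathcal Y$ be the concatenation of two copies of $\mathcal N_j$.
2. Apply Lemma 2 to the concatenation of $\mathcal Y$ and $\mathcal N^\circ$, repeating after each failure. Let $\pi$ be the result.
3. Apply Lemma 3 to $\mathcal N$, $\mathcal Y$ and $\pi$ with $h=2^{j+1}$. Call the result $\mathcal N_{j+1}$.

By induction, the matrix of $\mathcal N_j$ is at most $X^{2^j}$. So the last $\pi$ is sparse for $X^{D+1}$, and Lemma 4 finishes the call.

Each $\mathcal N_{j+1}$ is built on a copy of $\mathcal N$, so width and load do not accumulate over the loop. From one level of recursion to the next, the width is multiplied by $O(t)$, the load grows by at most $|\mathcal F|$, and $|S|$ shrinks by a factor of at least $q$. The depth is thus at most $\sqrt{\log k/\log\log k}$, and all widths and loads are $2^{O(\Lambda(k))}$ if the initial ones are constant. A call makes $O(\log D)=O(t)$ recursive calls in expectation. So the expected total number of calls is also $2^{O(\Lambda(k))}$. We have arrived at the following.

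**Theorem 1.** *Let $H$ be a Monge graph with a feasible price function, and let $F$ be a set of weighted edges among at most $k$ of its vertices. We can find a feasible price function for $H+F$, or establish that it has a negative cycle, in expected time*
$$2^{O(\Lambda(k))}\,(|H|+k^2)\log^{O(1)}|H|.$$
*The same expression bounds the space.*

*Proof.* Take three layers, with the first as input and the third as output. Attach one module to the second layer, with all exit edges and a zero-weight entry edge from each input $v$ to terminal $v$. From the second layer to the third, put a copy of each edge of $F$ and a zero-weight edge from each $v$ to $v$. For (N2), use the prices of $H$ on the first two layers and low prices on the third.

Call Solve with $S=K$. A returned function $\pi$ is feasible for the edges of $F$ and satisfies $\pi(v)\le\pi(u)+d_H(u,v)$ on $K$. So a completion of $\pi$ in $H$ agrees with $\pi$ on $K$ and is feasible for $H+F$. The bounds were shown above. □

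## 4 Computing the Girth

Let $G$ be a planar digraph with $n$ vertices and real weights. Loops are examined separately, and among parallel edges we keep a lightest one. We first look for a feasible price function. For this purpose we triangulate $G$ and make each edge present in both directions. Every added edge gets weight $\sum_e|w(e)|$, so it lies on no negative simple cycle. If $n$ is below a suitable constant, we use the Bellman–Ford algorithm.

Choose an integer $P=2^{\Theta(\Lambda(n))}$ such that the bound of Theorem 1 is $O(P(|H|+k^2))$ whenever $k,|H|\le n^2$. Put $B=P\lceil\log n\rceil$ and $r=B^6$. Then $\log r=O(\Lambda(n))$.

Apply Fact 3 and treat each piece recursively. If a piece has a negative cycle, we stop. Otherwise we have a feasible price function for each piece, and Fact 2 gives all dense distance graphs in $O(n\log r)$ time.

We define a Monge graph $\Gamma(R)$ for each region $R$. For a piece, it is the dense distance graph. For a region with children $R_1$ and $R_2$, start with the disjoint union of $\Gamma(R_1)$ and $\Gamma(R_2)$. Each vertex common to $R_1$ and $R_2$ has a copy in both graphs. Join one copy from each by two opposite edges of weight zero, called *links*. By induction, the links connect all copies of a vertex in $\Gamma(R)$ into a tree. Hence $\Gamma=\Gamma(G)$ has $O(n/\sqrt r)$ vertices and size $O(n\log r/\sqrt r)$. A negative cycle in any $\Gamma(R)$ implies one in $G$.

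We compute feasible price functions for the graphs $\Gamma(R)$ bottom-up. At a region with $n_R$ vertices, the prices of the two children are feasible for their disjoint union. We add the $O(\sqrt{n_R})$ links in at most $B$ batches of nearly equal size, using Theorem 1 for each batch. A batch has $O(1+\sqrt{n_R}/B)$ endpoints, so the expected time at $R$ is
$$O\big(BP\,(|\Gamma(R)|+n_R/B^2)\big).$$
Regions of equal depth consist of disjoint sets of pieces. Over these regions, the sizes $|\Gamma(R)|$ therefore sum to $O(n\log r/\sqrt r)$, and the numbers $n_R$ sum to $O(n)$. The expected time over all depths is
$$O\Big(P\log n\,\Big(\frac{Bn\log r}{\sqrt r}+\frac nB\Big)\Big)=O\Big(\frac{n\log r}{B}+n\Big)=O(n).$$

Unless a negative cycle is reported, we end with a feasible price function for $\Gamma$. The links force all copies of a vertex $v$ to have the same price $p(v)$. In each piece $R$, we compute a completion of the labels $p$ on $\partial R$ by the ordinary Dijkstra algorithm, in $O(r\log r)$ time. It agrees with $p$ on $\partial R$, because $p(v)\le p(u)+d_R(u,v)$ there. So these completions combine into a feasible price function for $G$.

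**Theorem 2.** *For a planar digraph with $n$ vertices and real edge weights, a Las Vegas algorithm finds a feasible price function, or detects a negative cycle, in $O(n\sqrt{\log n\log\log n})$ expected time and $O(n)$ space.*

*Proof.* Apart from the recursion, the expected time is $O(n\log r)=O(n\Lambda(n))$. The pieces have $O(n)$ vertices in total and $O(r)$ each, and $\Lambda(O(r))=o(\Lambda(n))$. The time bound follows by induction.

The dense distance graphs take $O(n)$ space. By the calculation above, so does each use of Theorem 1. The recursive calls are made one at a time. □

Once the weights are reduced, the linear-time algorithm of [10] gives single-source distances. For the girth, we discard the added edges and apply Fact 4 to the reduced weights. This proves our main result.

**Theorem 3.** *A Las Vegas algorithm computes the girth of a planar digraph with $n$ vertices and real edge weights in $O(n\sqrt{\log n\log\log n})$ expected time.*

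The space is linear except possibly in the call to Fact 4, where it is at most $O(n\log\log n)$.

## 5 Finding a Shortest Cycle

If the girth is finite, Fact 4 returns a shortest cycle for the reduced weights, and this cycle is also shortest for the original weights. It remains to produce a negative cycle when the girth is $-\infty$.

A negative cycle inside a piece is found by the recursion. Otherwise some batch of links created a negative cycle. We do a binary search over this batch with $O(\log n)=O(B)$ further uses of Theorem 1. It yields a subgraph $\Gamma'$ of $\Gamma$ with a feasible price function, and a link $(u,v)$ with $d_{\Gamma'}(v,u)<0$.

Replace each dense distance graph in $\Gamma'$ by a copy of its piece. The resulting graph $G'$ has size $O(n)$ and the same distances between vertices of $\Gamma'$. One search in $\Gamma'$, followed by Dijkstra's algorithm in each piece, gives all distances from $v$ in $G'$ in $O(n\log r)$ time. Breadth-first search along the edges that are tight for these distances then finds a simple shortest path from $v$ to $u$.

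Since $u$ and $v$ are copies of one vertex, this path corresponds to a negative closed walk in $G$ with $O(n)$ edges. We split the walk into simple cycles in linear time. One of them is negative, and it uses no added edge.

**Theorem 4.** *Within the expected time of Theorem 3, we can output a shortest cycle if the girth is finite, and a negative cycle if it is $-\infty$.*

## 6 Integer Weights

Now let all weights be integers that are at least $-C$, where $C\ge2$. We take $r=\lceil\log(nC)\rceil^{c}$ for a large constant $c$. If $r>n$, Theorem 3 already gives the bound we want. Otherwise we find prices for the pieces by Theorem 2 and build $\Gamma$ as before, in $O(n\log r)$ expected time. Let $N=O(n/\sqrt r)$ be the number of vertices of $\Gamma$, and choose an integer $\lambda=\Theta(\log n)$ with $2^\lambda\ge N$.

We compute prices for $\Gamma$ by the scaling method of [2, 3], in the form with overlapping vertex sets due to Li [21]. To find the sets using only searches, we borrow binary search over ball centres from [1], and increasing sampling rates with decreasing radii from [4]. What we add is that the method can then be run on a Monge graph.

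A phase with parameter $\varepsilon$ starts with prices under which links have reduced weight at least $-2\varepsilon$ and all other edges have non-negative reduced weight. Let $w'$ be the reduced weights with $\varepsilon$ added to each link, measured in units of $\varepsilon$, and let $w^+=\max\{w',0\}$. Only links can be negative under $w'$, and they weigh at least $-1$. If $\Gamma$ has no negative cycle, a closed walk with $j$ links has $w'$-weight at least $j$. The phase computes a feasible price function for $w'$. Adding it to the current prices lets us halve $\varepsilon$.

For a vertex set $U$, the induced subgraph $\Gamma[U]$ is a Monge graph of size $O(|U|\log r)$ under both $w'$ and $w^+$.

**Lemma 5.** *Given $U$ and $h>0$, we can find in $|U|\lambda^{O(1)}$ expected time $O(\lambda^2)$ sets $U_j\subseteq U$ such that:*

- *(a) $\sum_j|U_j|\le(1+1/\lambda)|U|$;*
- *(b) for each $j$, either $|U_j|\le0.9|U|$, or all $w^+$-distances in $\Gamma[U]$ between vertices of $U_j$ are at most $h/2$;*
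- *(c) each path in $\Gamma[U]$ of $w^+$-weight at most $h$ splits into $\lambda^{O(1)}$ parts, each a single edge or a path in some $\Gamma[U_j]$.*

*Proof.* All distances and balls refer to $w^+$ in the whole of $\Gamma[U]$. Let $\rho=h/8$. By searching from and to $O(\lambda)$ random vertices, we estimate the sizes of all out-balls and in-balls of radius $\rho$, with error at most $0.05|U|$ with high probability. Call a vertex *out-light* if the estimate for its out-ball is at most $0.6|U|$, and define *in-light* likewise.

Let $\mu$ be a sufficiently large constant multiple of $\lambda^2$. Put $\rho_i=\rho(1-i/(\lambda+1))$ and $\gamma=\rho/((\lambda+1)\lambda\mu)$. Write $O(A,x)$ for the set of vertices at distance at most $x$ from a set $A$. Initially no vertex is marked.

For $i=0,\dots,\lambda$, stage $i$ makes each out-light vertex a *centre* independently with probability $2^{i-\lambda}$. Using binary search, cut the list of centres greedily into maximal consecutive groups $A$ such that $O(A,\rho_i)$ contains at most $0.9|U|$ vertices that were unmarked at the start of the stage. For each group in turn, choose $x\in[\rho_{i+1},\rho_i-\gamma]$ with
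$$|O(A,x+\gamma)\setminus O(A,x)|\le|U|/(\lambda\mu).$$
Such an $x$ exists because the range contains $\lambda\mu$ disjoint shells. Output the currently unmarked part of $O(A,x+\gamma)$ as the next set, and then mark $O(A,x)$.

After stage $\lambda$, all out-light vertices are marked. Repeat the stages for the in-light vertices with the edges reversed. Finally output the unmarked vertices as the last set. If it is non-empty, pick one of its vertices and check that it is within distance $2\rho$ of all the others, in both directions. We start again if this check fails, if a single centre exceeds the limit for a group, or as soon as there are more than $\mu$ sets. Otherwise (a) and (b) hold.

We show that a restart is unlikely. Suppose that the estimates are accurate. Then the balls of radius $\rho$ about vertices of the last set have more than $|U|/2$ elements, so they intersect and the check succeeds. Also, the ball of a centre has at most $0.7|U|$ elements. So in each stage, every group but the last reaches more than $0.2|U|$ of the initially unmarked vertices.

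Fix a vertex $v$ and a stage $i$. If more than $c'\lambda2^{\lambda-i}$ out-light vertices reach $v$ within distance $\rho_i$, for a large constant $c'$, then $i\ge1$ and with high probability $v$ is marked by the end of stage $i-1$. Otherwise, by the Chernoff bound, only $O(\lambda)$ centres of stage $i$ reach $v$ within distance $\rho_i$, with high probability. The same holds for the reversed stages. So with high probability each stage has $O(\lambda)$ groups.

For (c), cut the path into $O(h/\gamma)=\lambda^{O(1)}$ subpaths of weight at most $\gamma$, separated by single edges. A subpath that is never marked lies in the last set. Otherwise consider the first group that marks one of its vertices. If the group uses out-balls, the subpath lies in that group's set from its first marked vertex onwards. If it uses in-balls, the same holds up to its last marked vertex. Remove this part and one adjacent edge, and repeat with the rest, which only later groups mark. This gives $O(\mu)$ parts per subpath. □

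Call $U$ *$h$-bounded* if each simple path in $\Gamma[U]$ of negative $w'$-weight has at most $h$ links. Such a path has $w^+$-weight at most $h$. The whole vertex set is $N$-bounded. We compute feasible prices for an $h$-bounded set $U$ recursively, assuming for now that $\Gamma$ has no negative cycle.

If $h<1$ or $|U|\le1$, the zero function is feasible. Otherwise apply Lemma 5. Every $U_j$ is $h$-bounded. A set of the second kind in (b) is even $h/2$-bounded, since a negative path in it extends to a closed walk of $w'$-weight less than $h/2$. Recurse on the non-empty sets with these bounds.

Now give all vertices of $U$ the label zero and perform $\lambda^{O(1)}$ rounds. In each round, improve the labels by a search under $w'$ in each $\Gamma[U_j]$, by a search in $\Gamma[U]$ without its links, and by relaxing the links. By (c), each label becomes the least $w'$-weight of a path in $\Gamma[U]$ ending at its vertex. These labels are feasible.

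Every call, including the base cases, tests its result with one search without links and one scan of the links. If the result is infeasible, our assumption was false and we report a negative cycle. By (b) the recursion has depth $O(\lambda)$, and by (a) the sets at each depth have total size $O(N)$. So a phase takes $N\lambda^{O(1)}$ expected time.

To start, give each vertex the least weight of a path ending there within its own dense distance graph. These prices lie in $[-nC,0]$, so after $O(\log(nC))$ phases we have completed one with $\varepsilon<1/N$. For large $c$, this takes $O(n)$ expected time in total.

The prices are now feasible when each link has weight $\varepsilon$. A simple path or cycle gains less than 1 from its links. By integrality, $\Gamma$ has no negative cycle, and a search from zero labels returns paths that are also shortest for the true weights. Their true weights form a feasible price function for $\Gamma$. We finish as in Section 4 and obtain the following.

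**Theorem 5.** *For a planar digraph with $n$ vertices and integer edge weights that are at least $-C$, a Las Vegas algorithm computes the girth in $O(n\log\log(nC))$ expected time. It also finds a feasible price function and a shortest cycle whenever these exist.*

## 7 Concluding Remarks

The girth of a real-weighted planar digraph can be found in $O(n\sqrt{\log n\log\log n})$ expected time, and so can negative cycles and single-source distances. For polynomially bounded integer weights, the bound drops to the $O(n\log\log n)$ known for non-negative weights.

We have not been able to prove $O(n\log\log n)$ for all real weights. By the argument of Section 4, it would be enough to replace the factor $2^{O(\Lambda(k))}$ in Theorem 1 by a polylogarithmic one. We also leave open whether our bounds can be achieved deterministically. For real weights, the only random choice is the sample in Lemma 2.

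## References

[1] V. Ashvinkumar, A. Bernstein, N. Cao, C. Grunau, B. Haeupler, Y. Jiang, D. Nanongkai, and H.-H. Su. Parallel, distributed, and quantum exact single-source shortest paths with negative edge weights. ESA 2024.

[2] A. Bernstein, D. Nanongkai, and C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS 2022.

[3] K. Bringmann, A. Cassis, and N. Fischer. Negative-weight single-source shortest paths in near-linear time: Now faster! FOCS 2023.

[4] K. Bringmann, N. Fischer, B. Haeupler, and R. Latypov. Near-optimal directed low-diameter decompositions. ICALP 2025.

[5] J. Erickson, K. Fox, and L. Lkhamsuren. Holiest minimum-cost paths and flows in surface graphs. STOC 2018.

[6] J. Fakcharoenphol and S. Rao. Planar graphs, negative weight edges, shortest paths, and near linear time. J. Comput. Syst. Sci. 72(5), 2006.

[7] J. T. Fineman. Single-source shortest paths with negative real weights in $\tilde O(mn^{8/9})$ time. STOC 2024.

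[8] P. Gawrychowski and A. Karczmarz. Improved bounds for shortest paths in dense distance graphs. ICALP 2018; arXiv:1602.07013.

[9] I. M. Hair, G. Z. Li, J. Li, and J. Zhang. Bellman-Ford in almost-linear time. arXiv:2607.19346, 2026.

[10] M. R. Henzinger, P. N. Klein, S. Rao, and S. Subramanian. Faster shortest-path algorithms for planar graphs. J. Comput. Syst. Sci. 55(1), 1997.

[11] G. F. Italiano, Y. Nussbaum, P. Sankowski, and C. Wulff-Nilsen. Improved algorithms for min cut and max flow in undirected planar graphs. STOC 2011.

[12] H. Kaplan, S. Mozes, Y. Nussbaum, and M. Sharir. Submatrix maximum queries in Monge matrices and partial Monge matrices, and their applications. ACM Trans. Algorithms 13(2), 2017.

[13] A. Karczmarz. Max $s,t$-flow oracles and negative cycle detection in planar digraphs. SODA 2024; arXiv:2311.01094.

[14] W. H. Kautz and R. C. Singleton. Nonrandom binary superimposed codes. IEEE Trans. Inform. Theory 10(4), 1964.

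[15] S. Khanna and J. Song. An $n^{2+o(1)}$ time algorithm for single-source negative weight shortest paths. arXiv:2602.16638, 2026.

[16] P. N. Klein. Multiple-source shortest paths in planar graphs. SODA 2005.

[17] P. N. Klein, S. Mozes, and C. Sommer. Structured recursive separator decompositions for planar graphs in linear time. STOC 2013.

[18] P. N. Klein, S. Mozes, and O. Weimann. Shortest paths in directed planar graphs with negative lengths: A linear-space $O(n\log^2n)$-time algorithm. ACM Trans. Algorithms 6(2), 2010.

[19] G. Z. Li, J. Li, S. Rao, and J. Zhang. Shortcutting for negative-weight shortest paths. Preprint, 2025.

[20] G. Z. Li, J. Li, and J. Zhang. Bellman-Ford in almost-linear time for dense graphs. arXiv:2602.16153, 2026.

[21] J. Li. Deterministic padded decompositions and negative-weight shortest paths. Preprint, 2025.

[22] H.-C. Liang and H.-I Lu. Minimum cuts and shortest cycles in directed planar graphs via noncrossing shortest paths. arXiv:1703.07964, 2017.

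[23] S. Mozes, C. Nikolaev, Y. Nussbaum, and O. Weimann. Minimum cut of directed planar graphs in $O(n\log\log n)$ time. SODA 2018; arXiv:1512.02068.

[24] S. Mozes and C. Wulff-Nilsen. Shortest paths in planar graphs with real lengths in $O(n\log^2n/\log\log n)$ time. ESA 2010; arXiv:0911.4963.

[25] O. Weimann and R. Yuster. Computing the girth of a planar graph in $O(n\log n)$ time. SIAM J. Discrete Math. 24(2), 2010.

[26] C. Wulff-Nilsen. Girth of a planar digraph with real edge weights in $O(n\log^3n)$ time. arXiv:0908.0697, 2009.

[27] Two disjoint shortest paths in planar digraphs. arXiv:2612.09589, 2026.
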